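\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Alt}{\mathsf{A}}
\newcommand{\Sym}{\mathsf{S}}

\begin{document}

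\title[Rationality and the multiplicity of class sizes]
{The rationality of conjugacy classes and a lower bound for the
multiplicity of class sizes of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and $m(G)$ the largest number of conjugacy
classes of $G$ having a common size. We prove the conjecture that
$|G|$ is bounded in terms of $m(G)$, which was known for solvable
groups and for simple groups. In particular, the $\Sym_3$-conjecture
has at most finitely many counterexamples. The proof counts Galois
conjugates of classes and of eigenvalues. It also shows that $m(G)$
grows at least like a fixed power of the largest prime divisor of
$|G|$.
\end{abstract}

\maketitle


\section{Introduction}

For an element $g$ of a finite group $G$, write $\QQ(g)$ for the
field generated by the numbers $\chi(g)$ with $\chi\in\Irr(G)$. This
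is the \emph{field of values} of the conjugacy class $g^G$. The
classes of the generators of $\langle g\rangle$ are the \emph{Galois
conjugates} of $g^G$. There are $[\QQ(g):\QQ]$ of them, and they all
have the same size. Irrationality therefore forces class sizes to
repeat. The amount of repetition is measured by
\[
m(G):=\max_{s\geq 1}\,
|\{K : K \text{ is a conjugacy class of } G \text{ and } |K|=s\}|,
\]
the \emph{largest multiplicity of the class sizes} of $G$.

Landau's theorem bounds $|G|$ in terms of the class number $k(G)$. In
connection with Brauer's Problem 1, A.~Moret\'o \cite{Moreto07} and
D.\,A.~Craven \cite{Craven08} proved the much stronger result that
$|G|$ is bounded in terms of the largest multiplicity of its
irreducible character degrees. The counterpart for conjugacy classes
is the following problem (see \cite{Jaikin05,Nguyen11}).

\begin{conjecture}\label{conj:main}
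The order of a finite group $G$ is bounded in terms of $m(G)$.
\end{conjecture}

A.~Jaikin-Zapirain \cite{Jaikin05} proved this for solvable groups.
In \cite{Nguyen11} it was proved for simple groups, and $|G|$ was
bounded in terms of the maximum of $m(G/L)$ over \emph{all} normal
subgroups $L$. To our knowledge, these are the best results so far.
One difficulty, absent for character degrees, is that there is no
evident comparison between $m(G/L)$ and $m(G)$.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj:main} is true for all finite groups.
\end{theorem}

The case $m(G)=1$ has its own history. The $\Sym_3$-conjecture, which
goes back to F.\,M.~Markel \cite{Markel73}, predicts that $\Sym_3$ is
the only nontrivial finite group whose class sizes are pairwise
distinct. The solvable case was settled in \cite{Zhang94,KLT95}, and
partial results on nonsolvable groups appear in \cite{AMO04}.

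\begin{corollary}\label{cor:S3}
Up to isomorphism, only finitely many finite groups have pairwise
distinct conjugacy class sizes.
\end{corollary}

The main step towards Theorem \ref{thm:main} is to control the prime
divisors of $|G|$. Here our bound is polynomial, which is best
possible up to the constants because $m(C_p)=p$.

\begin{theorem}\label{thm:prime}
There are absolute constants $c,\varepsilon>0$ such that
\[
m(G)\geq c\,p^{\varepsilon}
\]
whenever $p$ is a prime and $G$ is a finite group of order divisible
by $p$.
\end{theorem}

Galois conjugate classes share more than their size, and this
suggests a stronger form of Theorem \ref{thm:main}. Let $m^*(G)$ be
the largest number of classes of $G$ that have simultaneously the
same size, the same element order and the same field of values. Thus
$m^*(G)\leq m(G)$.

\begin{theorem}\label{thm:refined}
The order of a finite group $G$ is bounded in terms of $m^*(G)$.
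\end{theorem}

\begin{remark}
Our count of Galois conjugates resembles the one behind N.\,N.~Hung's
lower bound for the number of $p'$-degree characters \cite{Hung24}.
He sorts these characters by their $p$-rationality level, that is, by
the $p$-part $p^\beta$ of the conductor. A single character of level
$\beta\geq 2$ then supplies at least $p^{\beta-1}$ Galois conjugates
with the same degree and field of values. Our count runs the
other way: where few objects can share an invariant, few can have
large conductor. We apply it first to classes and then to the
eigenvalues of an element in a representation (Lemma
\ref{lem:eigen} and Proposition \ref{prop:abelian}). Galois
conjugation also plays a role in the earlier work on multiplicities
\cite{Jaikin05,Moreto07,Moreto21}.
\end{remark}

\begin{remark}
Rationality alone cannot bound the primes, as the symmetric groups
show. What it gives is a bound $y$ that is \emph{polynomial} in
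$m(G)$ and in the degree $n$ of the largest alternating composition
factor (Proposition \ref{prop:primes}). This turns out to be enough.
By a theorem of Erd\H{o}s and Tur\'an, half of the elements of $G$
have centralizer order at least $\exp(\frac13\log^2n)$ when $n$ is
large. Integers of that size with no prime factor above $y$ are so
sparse that one of them must be a centralizer order for many classes.
\end{remark}

\begin{remark}
Primes and composition factors of groups with small fields of values
have been studied by Farias e Soares \cite{Farias86}, Feit and Seitz
\cite{FS89}, Thompson \cite{Thompson08}, Tent \cite{Tent12} and
Trefethen \cite{Trefethen17}. Guo, Liu and Xiong \cite{GLX26}
recently showed that the abelian composition factors of a rational
group have order at most $5$. The result closest to Proposition
\ref{prop:primes} is Moret\'o's \cite{Moreto22}, which treats groups
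whose \emph{characters} have fields of bounded degree and also
depends on the largest alternating composition factor. The covering
by eigenspaces in our proof is the method of \cite{Farias86}. The
polynomial dependence is the additional feature that we need.
\end{remark}

Sections \ref{sec:galois} and \ref{sec:centralizers} turn the
hypothesis on multiplicities into two conditions that pass to
quotients. In Section \ref{sec:bounded} we deduce Theorems
\ref{thm:main} and \ref{thm:refined} from a bound on the prime
divisors of $|G|$. Sections \ref{sec:simple} and \ref{sec:linear}
contain the required results on simple groups and linear groups. The
bound on primes, and with it Theorem \ref{thm:prime}, is proved in
Section \ref{sec:lower}. The proofs depend on the classification of
finite simple groups.


\section{Galois conjugates and class sizes}\label{sec:galois}

In this section we record what a bound on $m(G)$ or $m^*(G)$ says
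about rationality.

All groups are finite. We write $\QQ_n$ for the $n$th cyclotomic
field, $\varphi$ for Euler's function and $\log$ for the natural
logarithm. The symbols $c_0,c_1,\dots$ denote absolute constants, all
at least $1$. We use the standard estimates
\begin{equation}\label{eq:phi}
\varphi(n)\geq \sqrt{n/2}\qquad\text{and}\qquad
\varphi(n)\geq n^{5/6}/c_0 \qquad (n\geq 1).
\end{equation}

For $g\in G$ of order $n$, put
\[
J(g):=\{j\in(\ZZ/n\ZZ)^\times : g^j \text{ is $G$-conjugate to } g\}.
\]
This subgroup corresponds to $\mathrm{Gal}(\QQ_n/\QQ(g))$. Its index
is $[\QQ(g):\QQ]$, the number of Galois conjugates of $g^G$. We call
$G$ \emph{$m$-semirational} if this index is at most $m$ for every
$g\in G$.

\begin{lemma}\label{lem:galois}
If $m^*(G)\leq m$, then $G$ is $m$-semirational. Every quotient of an
$m$-semirational group is $m$-semirational.
\end{lemma}

\begin{proof}
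The generators of $\langle g\rangle$ have the same centralizer, the
same order and the same field of values, so
$[\QQ(g):\QQ]\leq m^*(G)$. If $L\trianglelefteq G$, then inflation of
characters gives $\QQ(gL)\subseteq\QQ(g)$.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let an $m$-semirational group $G$ act linearly on a vector space of
dimension $d$ over any field. Let $\xi$ be an eigenvalue of $g\in G$,
of multiplicative order $o$. Then the $\xi$-eigenspace of $g$ has
dimension at most $md/\varphi(o)$. In particular, $o\leq 2(md)^2$.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. Let
$j\in J(g)$. The $\xi$-eigenspace of $g$ lies in the
$\xi^j$-eigenspace of $g^j$, and the latter has the same dimension as
the $\xi^j$-eigenspace of $g$. Now $o$ divides $\ord(g)$, and the
image of $J(g)$ in $(\ZZ/o\ZZ)^\times$ has index at most $m$. So
there are at least $\varphi(o)/m$ distinct eigenvalues $\xi^j$, which
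proves the first claim. Hence $\varphi(o)\leq md$, and the second
claim follows from \eqref{eq:phi}.
\end{proof}

Let $\tau_w(N)$ be the number of ways to write $N$ as an ordered
product of $w$ positive integers. This function is multiplicative,
$\tau_1(N)=1$, and
\begin{equation}\label{eq:tau}
\sum_{a\geq0}\tau_w(p^a)p^{-as}=(1-p^{-s})^{-w}
\end{equation}
for every prime $p$ and every $s>0$. The next definition lets us
treat $m(G)$ and $m^*(G)$ together.

\begin{definition}
Let $m,w$ be positive integers. An \emph{$(m,w)$-group} is an
$m$-semirational group that has, for every $N$, at most $m\tau_w(N)$
conjugacy classes of elements with centralizer of order $N$.
\end{definition}

\begin{lemma}\label{lem:mw}
Let $G$ be a group and $m$ a positive integer.
\begin{enumerate}[\rm(i)]
\item If $m(G)\leq m$, then $G$ is an $(m,1)$-group.
\item If $m^*(G)\leq m$, then $G$ is an $(m,w)$-group for
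$w=2(2\cdot m!)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $G$ is $m$-semirational by Lemma \ref{lem:galois}, and
(i) follows.

For (ii), suppose that $|\bC_G(g)|=N=\prod p^{a_p}$, the product
being over the primes dividing $N$. Then $\ord(g)$ divides $N$, and
$\QQ(g)$ is a subfield of $\QQ_N$ of degree at most $m$. Such
subfields correspond to the subgroups of order at most $m$ in the
character group of $(\ZZ/N\ZZ)^\times$. Each of these subgroups is
determined by an $m$-tuple of characters of order dividing $m!$. The
group $(\ZZ/p^{a_p}\ZZ)^\times$ has a cyclic subgroup of index at
most $2$, so it has at most $2\cdot m!$ characters of order dividing
$m!$. Hence the number of possibilities for the pair
$(\ord(g),\QQ(g))$ is at most
\[
\prod_{p\mid N}(a_p+1)\frac w2
\leq\prod_{p\mid N}\bigl(1+a_p(w-1)\bigr)
\leq\prod_{p\mid N}\binom{a_p+w-1}{a_p}=\tau_w(N).
\]
Each pair occurs for at most $m$ classes with centralizer order $N$.
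\end{proof}


\section{Moments of centralizer orders}\label{sec:centralizers}

In this section we replace the bound on multiplicities by an
inequality that every quotient inherits. For $0<s\leq1$ define
\begin{equation}\label{eq:zeta}
Z_G(s):=\sum_{g^G}|\bC_G(g)|^{-s}
=\frac1{|G|}\sum_{g\in G}|\bC_G(g)|^{1-s},
\end{equation}
where the first sum runs over the conjugacy classes of $G$. The class
equation says that $Z_G(1)=1$.

\begin{lemma}\label{lem:zeta}
Let $G$ be an $(m,w)$-group, and suppose that all prime divisors of
$|G|$ are at most $y$. For every quotient $X$ of $G$ and all
$0<s\leq 1$,
\[
Z_X(s)\leq Z_G(s)\leq m\prod_{p\leq y}(1-p^{-s})^{-w}.
\]
\end{lemma}

\begin{proof}
Let $X=G/L$. The second orthogonality relation gives
$|\bC_X(gL)|\leq|\bC_G(g)|$, so the first inequality follows from the
second expression in \eqref{eq:zeta}. The first expression gives
$Z_G(s)\leq m\sum_N\tau_w(N)N^{-s}$, where $N$ runs over the positive
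integers with no prime factor above $y$. Now apply \eqref{eq:tau}.
\end{proof}

\begin{lemma}\label{lem:consequences}
In the situation of Lemma \ref{lem:zeta}, put $b:=wy$ and
$z:=4^bm$.
\begin{enumerate}[\rm(i)]
\item Every subgroup $Y$ of $X$ contains an element $x$ with
$|\bC_X(x)|\leq (z[X:Y])^2$.
\item $k(X)\leq 3m\,(2\log(3|X|))^{b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<s\leq1$ we have $1-p^{-s}\geq1-2^{-s}\geq s/2$, and so
$Z_X(s)\leq m(2/s)^b$.

Taking $s=1/2$, we see that the average of $|\bC_X(x)|^{1/2}$ over
$X$ is at most $z$. Its average over $Y$ is then at most $z[X:Y]$,
which gives (i). For (ii), take $s=1/\log(3|X|)$ in the inequality
$k(X)\leq|X|^sZ_X(s)$ and note that $|X|^s<3$.
\end{proof}


\section{Groups with bounded multiplicity}\label{sec:bounded}

In this section we derive Theorems \ref{thm:main} and
\ref{thm:refined} from the following result, which is proved in
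Section \ref{sec:lower}. Nothing from the present section is used in
its proof.

\begin{theorem}\label{thm:primes-mw}
There are an absolute constant $\gamma\geq1$ and a function $C$ such
that every prime divisor of the order of an $(m,w)$-group is at most
$C(w)\,m^{\gamma}$.
\end{theorem}

We also need three known theorems.

\begin{theorem}\label{thm:known}
The following hold.
\begin{enumerate}[\rm(i)]
\item {\rm(Hartley \cite{Hartley92})} If a group has an element whose
centralizer has order at most $t$, then it has a solvable normal
subgroup whose index is bounded in terms of $t$.
\item {\rm(Keller \cite{Keller11})} There is an absolute constant
$\beta>0$ such that $k(R)\geq|R|^\beta$ for every solvable group $R$
with trivial Frattini subgroup.
\item {\rm(Shalev \cite{Shalev93})} If a $p$-group has an
automorphism of order $p^a$ with exactly $p^t$ fixed points, then its
derived length is bounded in terms of $p$, $a$ and $t$.
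\end{enumerate}
\end{theorem}

By Lemma \ref{lem:mw}, the next theorem contains Theorems
\ref{thm:main} and \ref{thm:refined}, and hence Corollary
\ref{cor:S3}. Its proof may be compared with the treatment of
solvable groups in \cite{Jaikin05}.

\begin{theorem}\label{thm:mw}
The order of an $(m,w)$-group is bounded in terms of $m$ and $w$.
\end{theorem}

\begin{proof}
Let $G$ be an $(m,w)$-group. Throughout the proof, \emph{bounded}
means bounded in terms of $m$ and $w$. By Theorem
\ref{thm:primes-mw}, Lemma \ref{lem:consequences} applies with
bounded $y$, $b$ and $z$.

By Lemma \ref{lem:consequences}(i), $G$ has an element with
centralizer of order at most $z^2$. Theorem \ref{thm:known}(i)
provides a solvable normal subgroup $R$ of bounded index $i$.

Let $F:=\Phi(R)$, a nilpotent normal subgroup of $G$, and let
$u:=|R/F|$. The Frattini subgroup of $R/F$ is trivial. Also, each
class of $G/F$ inside $R/F$ splits into at most $i$ classes of $R/F$.
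Theorem \ref{thm:known}(ii) and Lemma \ref{lem:consequences}(ii) now
give
\[
u^\beta\leq k(R/F)\leq i\,k(G/F)\leq 3im\,(2\log(3iu))^b.
\]
Therefore $u$ is bounded, and so is $[G:F]$.

By Lemma \ref{lem:consequences}(i), there is $x\in F$ such that
$|\bC_G(x)|$ is bounded. Let $P$ be a Sylow $p$-subgroup of $F$, with
$p\leq y$. Since $F$ is nilpotent, $x$ induces on $P$ an automorphism
of $p$-power order. Both its order and its number of fixed points are
at most $|\bC_G(x)|$. By Theorem \ref{thm:known}(iii), $P$ has
bounded derived length. Hence $F$ has bounded derived length.

Finally, consider the derived series
$F=F^{(0)}\geq F^{(1)}\geq\cdots$. Apply Lemma
\ref{lem:consequences}(i) to $X=G/F^{(j+1)}$ and
$Y=F^{(j)}/F^{(j+1)}$. As $Y$ is abelian, we obtain
$|Y|\leq(z[X:Y])^2$, that is,
\[
[G:F^{(j+1)}]\leq z^2\,[G:F^{(j)}]^3.
\]
A bounded number of these steps leads from $[G:F]$ to $|G|$.
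\end{proof}


\section{Simple groups}\label{sec:simple}

In this section we prove three facts about composition factors. We
count the Tits group among the sporadic groups, and refer to
\cite{GLS98} for standard properties of the simple groups.

\subsection{Groups of Lie type}

\begin{proposition}\label{prop:Lie}
Let $G$ be $m$-semirational and $S$ a nonabelian composition factor
of $G$ that is not alternating. Then every prime divisor of $|S|$ is
at most $(2m)^{c_1}$.
\end{proposition}

\begin{proof}
We may assume that $S$ is of Lie type. Passing to a quotient, we may
also assume that $S$ is a simple direct factor of a minimal normal
subgroup of $G$. An element of $G$ that conjugates one nontrivial
element of $S$ to another must normalize $S$. So the generators of a
cyclic subgroup of $S$ lie in at most $m$ orbits of $\Aut(S)$. It
follows that $S$ is $m'$-semirational, where $m':=m\,|\Out(S)|$.

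Let $r$ be the rank of the underlying algebraic group, and let $q$ be
the prime power in the usual name of $S$. (For the Suzuki and Ree
groups, $q$ is an odd power of $2$ or $3$.) Every prime divisor of
$|S|$ is at most $q^{2r}$, and $|\Out(S)|\leq24\log_2(q^r)$.

Suppose first that $r\leq8$. Then $S$ acts faithfully, in its
defining characteristic, on the Lie algebra of the adjoint algebraic
group, which has dimension at most $248$. Either $S$ is a Suzuki
group or it contains $SL_2(q)$ or $PSL_2(q)$. In each case $S$ has a
semisimple element $x$ of order at least $(q-1)/2$. The order of $x$
is the least common multiple of the orders of its eigenvalues, so
Lemma \ref{lem:eigen} gives
\begin{equation}\label{eq:small}
(q-1)/2\leq\bigl(2(248m')^2\bigr)^{248}.
\end{equation}

Now suppose that $r\geq9$. Then $S$ is the quotient by scalars of a
quasisimple classical group $\widehat S$, whose natural module $V$
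has dimension at most $2r+1$. Let $t:=\lfloor r/2\rfloor$. The group
$\widehat S$ contains $SL_t(q)$, acting naturally on a
$t$-dimensional subspace of $V$ (totally singular if $V$ carries a
form). A Singer cycle of $SL_t(q)$ has eigenvalues $\xi$ and $\xi^q$,
where $\xi$ has order $(q^t-1)/(q-1)$. On the $S$-module
$V\otimes V^*$ it therefore has the eigenvalue $\xi^{q-1}$, of order
at least $(q^t-1)/(q-1)^2\geq q^{t-2}\geq q^{r/5}$. By Lemma
\ref{lem:eigen},
\begin{equation}\label{eq:large}
q^{r/5}\leq2\bigl((2r+1)^2m'\bigr)^2.
\end{equation}

Since $r\leq\log_2(q^r)$, each of \eqref{eq:small} and
\eqref{eq:large} yields $q^r\leq(2m\log_2(q^r))^{c}$ for an absolute
constant $c$. As $(\log_2(q^r))^c=O(q^{r/2})$, we conclude that
$q^{2r}\leq(2m)^{c_1}$ for a suitable $c_1$.
\end{proof}

\subsection{Alternating groups}

Erd\H{o}s and Tur\'an \cite{ET65} proved that, for each fixed
$\eta>0$, the proportion of elements of $\Sym_n$ of order at least
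$\exp((\frac12-\eta)\log^2n)$ tends to $1$ as $n\to\infty$. Fix
$n_0\geq8$ such that, for all $n\geq n_0$, at least half of the
elements in each coset of $\Alt_n$ in $\Sym_n$ have order at least
$\exp(\frac13\log^2n)$.

\begin{proposition}\label{prop:alt}
If $G$ has a composition factor $\Alt_n$ with $n\geq n_0$, then at
least half of the elements of $G$ have order at least
$\exp(\frac13\log^2n)$.
\end{proposition}

\begin{proof}
The conclusion lifts from a quotient of $G$ to $G$. So we may assume
that $S\cong\Alt_n$ is a direct factor of a minimal normal subgroup
of $G$. It suffices to treat each coset $Sg$ separately.

Let $t\geq1$ be least such that $g^t$ normalizes $S$. For $x\in S$,
\[
(xg)^t=x\,(gxg^{-1})\cdots(g^{t-1}xg^{1-t})\,g^t.
\]
The elements $g^ixg^{-i}$ with $0<i<t$ lie in other simple factors,
and so they centralize $S$. Thus $(xg)^t$ acts on $S$ as $xg^t$ does.
As $x$ runs through $S$, this automorphism runs once through a coset
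of $\Alt_n$ in $\Aut(S)=\Sym_n$. Its order divides $\ord(xg)$, and
the result follows from the choice of $n_0$.
\end{proof}

\subsection{Sylow subgroups}

For an integer $n\geq2$, let $\mathcal A_n$ be the class of groups
with no composition factor $\Alt_j$ for $j>\max\{n,4\}$. This class
is closed under taking quotients.

\begin{lemma}\label{lem:sylow}
Every simple group $S\in\mathcal A_n$, abelian or not, has a Sylow
subgroup $Q$ such that
\[
|S|\leq|Q|^{c_2}\,[Q:B]^{3\log_2n}
\]
for every abelian subgroup $B$ of $Q$.
\end{lemma}

\begin{proof}
If $S$ is abelian, take $Q=S$. If $S$ is of Lie type, then
$|S|\leq|Q|^3$ for a Sylow subgroup $Q$ in the defining
characteristic. Any finite set of simple groups can be accommodated
by enlarging $c_2$. We may therefore assume that $S=\Alt_j$ with $j$
large and $j\leq n$.

Let $Q$ be a Sylow $2$-subgroup, so that $|Q|\geq2^{j-1}/(j+1)$. The
order of an abelian permutation group is at most the product of its
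orbit lengths, whence $|B|\leq3^{j/3}$. For large $j$ this gives
$[Q:B]\geq2^{j/3}$, and so $|S|\leq n^j\leq[Q:B]^{3\log_2n}$.
\end{proof}


\section{Semirational linear groups}\label{sec:linear}

In this section we show that an $m$-semirational subgroup of
$GL_d(\CC)$ in $\mathcal A_n$ has order at most $(2mn)^{O(d)}$.

\subsection{Abelian subgroups}

The idea is that a large abelian group has an element with many
eigenvalues close to, but different from, $1$. These eigenvalues have
large conductor, so most of their Galois conjugates are far from $1$.
The dimension leaves no room for all of them.

\begin{proposition}\label{prop:abelian}
Let $H\leq GL_d(\CC)$ be $m$-semirational and $A\leq H$ abelian. Then
$|A|\leq(2m)^{c_3d}$.
\end{proposition}

\begin{proof}
Diagonalize $A$, with diagonal characters
$\lambda_1,\dots,\lambda_d$. Put
\[
A_i:=\{a\in A:\lambda_1(a)=\dots=\lambda_{i-1}(a)=1\}
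\quad\text{and}\quad b_i:=|\lambda_i(A_i)|,
\]
so that $|A|=b_1\cdots b_d$. For an integer $K\geq2$, let
$I_K:=\{i:b_i\geq K^4\}$. We claim that
\begin{equation}\label{eq:IK}
|I_K|\leq 4c_0md/K.
\end{equation}

\medskip

(a) There is $a\in A$ such that, for all $i\in I_K$, the argument of
$\lambda_i(a)$ lies in $(0,2\pi K^{-4}]$. To see this, treat the
indices in increasing order. Multiplying $a$ by the elements of $A_i$
leaves the earlier coordinates unchanged and moves $\lambda_i(a)$
through a full coset of the group of $b_i$th roots of unity. That
coset meets the given arc.

Let $\Omega$ be the multiset of those eigenvalues of $a$ that have
order at least $K^4$. It contains $\lambda_i(a)$ for every
$i\in I_K$. It is also invariant under $\xi\mapsto\xi^j$ for all $j$
in the group $J:=J(a)$, formed with respect to $H$.

\medskip

(b) Let $\xi\in\Omega$ and $0<|t|<K$. Then $\omega:=\xi^t$ has order
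$o\geq K^3$. The image $\overline J$ of $J$ in $(\ZZ/o\ZZ)^\times$
has index at most $m$. The sum $\sum_{j\in\overline J}\omega^j$ is
the average of the Gauss sums
$\sum_{j\in(\ZZ/o\ZZ)^\times}\psi(j)\omega^j$ over the characters
$\psi$ of $(\ZZ/o\ZZ)^\times$ that are trivial on $\overline J$. As
$\omega$ is a primitive $o$th root of unity, each of these Gauss sums
has absolute value at most $\sqrt o$, whether or not $\psi$ is
primitive (see \cite[\S9.2]{MV07}). By \eqref{eq:phi},
\[
\Bigl|\frac1{|J|}\sum_{j\in J}\xi^{tj}\Bigr|
\leq\frac{m\sqrt o}{\varphi(o)}\leq c_0m\,o^{-1/3}\leq\frac{c_0m}K.
\]
Summing over $\xi$ and using the $J$-invariance of $\Omega$, we
obtain
\[
\Bigl|\sum_{\xi\in\Omega}\xi^t\Bigr|\leq\frac{c_0md}K
\qquad(0<|t|<K).
\]

\medskip

(c) On the unit circle, consider the nonnegative function
\[
f(\xi):=|1+\xi+\dots+\xi^{K-1}|^2=K+\sum_{0<|t|<K}(K-|t|)\,\xi^t.
\]
By (b), we have $\sum_{\xi\in\Omega}f(\xi)\leq dK+c_0mdK\leq2c_0mdK$.
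If $i\in I_K$, then $\lambda_i(a)^t$ has argument in $[0,\pi/4]$ for
$0\leq t<K$, and so $f(\lambda_i(a))\geq K^2/2$. This proves
\eqref{eq:IK}.

\medskip

(d) Apply \eqref{eq:IK} with $K=2^u$ for $u=1,2,\dots$. Since
$\log_2b_i\leq4+4\lfloor\log_{16}b_i\rfloor$, we get
\begin{align*}
\log_2|A|\leq4d+4\sum_{u\geq1}|I_{2^u}|
&\leq4d\Bigl(1+\sum_{u\geq1}\min\{1,\,4c_0m2^{-u}\}\Bigr)\\
&\leq4d\bigl(3+\log_2(4c_0m)\bigr).
\end{align*}
The proposition follows.
\end{proof}

\subsection{The general case}

\begin{lemma}\label{lem:solvable}
Every $H\in\mathcal A_n$ has a solvable subgroup $R$ such that
\[
|H|\leq|R|^{c_2}\,[R:A]^{3\log_2n}
\]
for every abelian subgroup $A$ of $R$.
\end{lemma}

\begin{proof}
We use induction on $|H|$, the trivial group being clear. Let $L$ be
a minimal normal subgroup of $H$, a direct power of a simple group
$S$. Let $Q$ be a Sylow subgroup of $L$ for the prime chosen for $S$
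in Lemma \ref{lem:sylow}. An abelian subgroup $B$ of $Q$ lies in the
product of its projections to the simple factors, and so
\begin{equation}\label{eq:L}
|L|\leq|Q|^{c_2}\,[Q:B]^{3\log_2n}.
\end{equation}

Let $T/L$ be the solvable subgroup of $H/L$ given by induction. By
the Frattini argument, $T=L\bN_T(Q)$. Choose $R$ minimal subject to
$Q\leq R\leq\bN_T(Q)$ and $T=LR$. By minimality, $(R\cap L)/Q$ lies
in every maximal subgroup of $R/Q$, and hence is nilpotent. As
$R/(R\cap L)\cong T/L$, the group $R$ is solvable.

We have $|R|\geq|T/L|\,|Q|$. For an abelian subgroup $A$ of $R$, we
also have
\[
[R:A]=[T:AL]\,[R\cap L:A\cap L]\geq[T/L:AL/L]\,[Q:A\cap Q].
\]
It remains to multiply the inequality for $H/L$ and $AL/L$ by
\eqref{eq:L} with $B=A\cap Q$.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $H\leq GL_d(\CC)$ be an $m$-semirational group in $\mathcal A_n$.
Then $|H|\leq(2mn)^{c_4d}$.
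\end{theorem}

\begin{proof}
Take $R$ as in Lemma \ref{lem:solvable}. By Dornhoff's theorem
\cite{Dornhoff70}, a finite solvable subgroup of $GL_d(\CC)$ has an
abelian normal subgroup of index at most
$2^{4d/3-1}3^{10d/9-1/3}<9^d$. Let $A$ be such a subgroup of $R$.
Proposition \ref{prop:abelian} gives $|R|\leq9^d(2m)^{c_3d}$, and
$[R:A]^{3\log_2n}\leq n^{10d}$. The result now follows from Lemma
\ref{lem:solvable}.
\end{proof}


\section{A lower bound for $m(G)$ in terms of a prime}\label{sec:lower}

In this section we prove Theorems \ref{thm:primes-mw} and
\ref{thm:prime}. We begin with the bound that rationality gives on
its own.

\begin{proposition}\label{prop:primes}
Let $G$ be an $m$-semirational group in $\mathcal A_n$. Then every
prime divisor $p$ of $|G|$ satisfies $p\leq(2mn)^{c_5}$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:Lie} and the definition of $\mathcal A_n$,
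we may assume that no nonabelian composition factor of $G$ has order
divisible by $p$. We may also assume that $p>8m^3$. Replacing $G$ by
a quotient, we arrange that $p$ divides $|G|$ but does not divide the
order of any proper quotient.

Let $V$ be a minimal normal subgroup of $G$. Then $p$ divides $|V|$,
so $V\cong\FF_p^{\,d}$ for some $d\geq1$. The group $H:=G/\bC_G(V)$
is an $m$-semirational $p'$-group in $\mathcal A_n$. Its faithful
representation on $V$ lifts to characteristic zero, and Theorem
\ref{thm:linear} gives
\[
|H|\leq(2mn)^{c_4d}.
\]

Choose one generator for each subgroup of index at most $m$ in
$\FF_p^\times$, and let $\Lambda$ be the set of these generators.
Then $|\Lambda|\leq m$. For $0\neq v\in V$, the subgroup $J(v)$ of
$\FF_p^\times$ has index at most $m$. So $v$ lies in the
$\lambda$-eigenspace of $h$ for some $\lambda\in\Lambda$ and
$h\in H$.

For $\lambda\in\Lambda$, \eqref{eq:phi} gives
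$\varphi(\ord(\lambda))\geq\sqrt{(p-1)/(2m)}\geq2m$. By Lemma
\ref{lem:eigen}, each of the above eigenspaces has dimension at most
$d/2$. Counting nonzero vectors, we find that
\[
p^d-1\leq m\,|H|\,(p^{d/2}-1).
\]
Hence $p^{d/2}<m(2mn)^{c_4d}$, and so $p<m^2(2mn)^{2c_4}$.
\end{proof}

To remove the dependence on $n$, we evaluate $Z_G$ slightly to the
left of $1$. The choice of the point is Rankin's trick from the
theory of integers without large prime factors (see
\cite[\S7.1]{MV07}).

\begin{proof}[Proof of Theorem \ref{thm:primes-mw}]
Let $G$ be an $(m,w)$-group. Let $n$ be the least integer such that
$n\geq\max\{n_0,2m\}$ and $G\in\mathcal A_n$. By Proposition
\ref{prop:primes}, all prime divisors of $|G|$ are at most
\[
y:=n^{c},\qquad\text{where } c:=2c_5.
\]
If $n=\max\{n_0,2m\}$, we are done. So assume that $n$ is larger.
Then $\Alt_n$ is a composition factor of $G$.

Put $\delta:=1/\log y\leq1/2$. Since $|\bC_G(g)|\geq\ord(g)$,
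Proposition \ref{prop:alt} and \eqref{eq:zeta} give
\[
Z_G(1-\delta)\geq\tfrac12\exp\bigl(\tfrac13\delta\log^2n\bigr)
=\tfrac12\,n^{1/(3c)}.
\]

For an upper bound, note that $p^{\delta-1}\leq\min\{e/p,\,2^{-1/2}\}$
for every prime $p\leq y$, and that $-\log(1-u)\leq2u$ for
$0\leq u\leq2^{-1/2}$. By Mertens' theorem,
$\sum_{p\leq y}1/p\leq\log(c_6\log y)$. Lemma \ref{lem:zeta}
therefore yields
\[
Z_G(1-\delta)\leq m\exp\Bigl(2ew\sum_{p\leq y}\frac1p\Bigr)
\leq m\,(c_6\log y)^{6w}.
\]

Comparing the two bounds, we obtain
\[
n^{1/(3c)}\leq2m\,(c_6c\log n)^{6w}\leq D(w)\,m\,n^{1/(6c)}
\]
for some $D(w)$ depending only on $w$. Thus $n\leq(D(w)m)^{6c}$ and
$y\leq(D(w)m)^{6c^2}$, as required.
\end{proof}

This completes the proofs of Theorems \ref{thm:main} and
\ref{thm:refined}.

\begin{proof}[Proof of Theorem \ref{thm:prime}]
By Lemma \ref{lem:mw}(i), $G$ is an $(m(G),1)$-group. Theorem
\ref{thm:primes-mw} gives $p\leq C(1)\,m(G)^\gamma$, so we may take
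$\varepsilon=1/\gamma$ and $c=C(1)^{-1/\gamma}$.
\end{proof}

We end with two questions that our arguments leave open. First, we
have not made the bound in Theorem \ref{thm:main} explicit, and
Corollary \ref{cor:S3} does not decide the $\Sym_3$-conjecture
itself. Second, our exponent $\varepsilon$ is very small. When $p>2$
and $p-1$ is a square, the Frobenius group
$G=C_p\rtimes C_{\sqrt{p-1}}$ has $m(G)=\sqrt{p-1}$. It would be
interesting to know whether Theorem \ref{thm:prime} holds with
$\varepsilon=1/2$.


\end{document}
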